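# Pointwise ergodic theorems along polynomials and primes for nilpotent groups of every step

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that polynomial ergodic averages of one function converge almost everywhere for every measure-preserving action of a nilpotent group. This is the linear case of the Furstenberg–Bergelson–Leibman conjecture, previously known for groups of step at most two. We allow any number of integer or prime variables. For both averages and truncated singular integrals we prove $r$-variation ($r>2$), oscillation and vector-valued maximal inequalities on $L^p$, $1<p<\infty$.

## 1. Introduction

Let $T_1,\dots,T_J$ be invertible measure-preserving transformations of a $\sigma$-finite measure space $X$ that generate a nilpotent group. Let $P_1,\dots,P_J$ be integer-valued polynomials on $\mathbb Z^k$, and put
$$T(n)=T_1^{P_1(n)}\cdots T_J^{P_J(n)}.$$
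Fix $0\le k'\le k$. Let $\varpi(n)=\prod_{j>k'}\Lambda'(n_j)$, where $\Lambda'(m)=\log|m|$ if $|m|$ is prime and $\Lambda'(m)=0$ otherwise. Let $\Omega$ be a nonempty open convex subset of the unit ball of $\mathbb R^k$ with $0\in\overline\Omega$. For $t\ge1$ define
$$A_tf(x)=\frac1{\vartheta(t)}\sum_{n\in t\Omega}\varpi(n)f(T(n)x),\qquad \vartheta(t)=\sum_{n\in t\Omega}\varpi(n),$$
with $A_t=0$ if $\vartheta(t)=0$. If $0\in\Omega$, define also
$$H_tf(x)=\sum_{n\in t\Omega\setminus\{0\}}\varpi(n)\mathcal K(n)f(T(n)x).$$
Here $|\mathcal K(y)|\le|y|^{-k}$, $|\mathcal K(y+h)-\mathcal K(y)|\le|h||y|^{-k-1}$ for $2|h|\le|y|$, and $\int_{t'\Omega\setminus t\Omega}\mathcal K=0$ for $0<t<t'$.

Write $V^r(a_t)=\sup_{t_0<t_1<\cdots}(\sum_j|a_{t_{j+1}}-a_{t_j}|^r)^{1/r}$.

**Theorem 1.** *Let $M_t$ be $A_t$ or $H_t$, and let $1<p<\infty$. For every $f\in L^p(X)$, the functions $M_tf$ converge almost everywhere and in $L^p$ as $t\to\infty$. Moreover, for every $r>2$ and every sequence $1\le t_0\le t_1\le\cdots$,*
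$$\|V^r(M_tf)\|_p\lesssim\|f\|_p,\tag{a}$$
$$\Big\|\Big(\sum_j\sup_{t_j\le t\le t_{j+1}}|M_tf-M_{t_j}f|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,\tag{b}$$
$$\Big\|\Big(\sum_\iota\sup_t|M_tf_\iota|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_\iota|f_\iota|^2\Big)^{1/2}\Big\|_p.\tag{c}$$
*The constants depend only on $p,r,k,J,\Omega$, the degrees of the $P_j$, and the step.*

In particular, when $k=1$, the averages $\frac1N\sum_{n\le N}f(T(n)x)$ converge almost everywhere. By partial summation, so do the unweighted averages over primes. The restriction $p>1$ is necessary [BM].

### Previous results

Furstenberg, Bergelson and Leibman [BL] conjectured almost everywhere convergence of polynomial averages of products of bounded functions for all nilpotent actions. The *linear case* is the case of one function.

* **Commuting transformations.** The theory begins with Bourgain [Bo]. Inequality (a) is due to Mirek, Stein and Trojan [MST] and, with primes, to Trojan [Tr]. With primes, (b) is due to Mehlhop and Słomian [MeS], and (c) to Mehlhop [Me]. Integer averages over boxes with independent side lengths were recently settled in [HKL].
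* **Step two.** For one integer variable, Ionescu, Magyar, Mirek and Szarek [IMMS] proved convergence of $A_tf$ and the maximal inequality for $p>1$. They also proved a variational inequality along lacunary times for $r>\max(p,p')$. Ionescu, Magyar and Wainger [IMW] proved $\ell^2$ boundedness of the singular integral. Some quadratic cases were treated earlier in [IMSW].
* **Higher step.** The linear case in arbitrary step is called "the primary goal" in [IMMS], where the lack of a Weyl inequality is identified as the obstacle. The 2026 paper [KKS] records step two as the only known noncommutative case.

Theorem 1 settles the linear case in every step. Taking $X$ to be the group itself, it gives $\ell^p$ bounds for maximal and singular Radon transforms on all discrete nilpotent groups; the $\ell^2$ problems were posed in [IMW]. The prime variables, the full range in (a), and inequalities (b) and (c) go beyond [IMMS, IMW] already in step two.

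We do not treat products of several functions, or general boxes with independent side lengths. The Dunford–Zygmund theorem of [Me] does extend.

**Corollary 2.** *Let $A^1_t,\dots,A^m_t$ be averages as above, arising from $m$ nilpotent groups acting on $X$. No relation between the groups is assumed. For $f\in L^p$, $1<p<\infty$, the functions $A^1_{t_1}\cdots A^m_{t_m}f$ have a maximal function in $L^p$ and converge almost everywhere as $\min t_j\to\infty$.*

*Proof.* Positivity and (c) give the maximal bound. By induction, $A^2_{t_2}\cdots A^m_{t_m}f$ converges to some $h$. Its maximal deviation $e_u$ from $h$ over $t_2,\dots,t_m\ge u$ decreases to $0$ in $L^p$. Hence $\sup_tA^1_te_u$ decreases to $0$ almost everywhere. Since $A_t^1h$ converges, the claim follows. ∎

### Method

There are three main steps.

1. A long word in a polynomial map has a singular locus of large codimension. Birch's method [Bi] then gives a Weyl inequality in any step (§§3–4).
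2. We compare the discrete operator, in physical space, with an operator on the product of a real group and a profinite group (§5). No induction along the central series is needed.
3. A short positivity argument gives a noncommutative sampling theorem of Ionescu–Wainger type (§6).

The use of high powers of $T^*T$ follows [C1, IMW, IMMS]. That convolution improves singularities of morphisms is a theme of [GH]. The denominators in §6 come from [IW], and the adelic viewpoint from [KMT, Ta]. The final splitting of scales follows the commutative theory [MST, Tr, Me].

## 2. Preliminaries

We write $e(x)=e^{2\pi ix}$, and $\|\cdot\|_{\mathbb T}$ for the sup-distance to the integer lattice. An operator norm without subscript is an $L^2$ norm. Primes are denoted by $\wp$. The constants $c,C>0$ may change from line to line.

### 2.1. Seminorms

Let $\mathcal N$ be $V^r$ with $r>2$, or the oscillation seminorm in (b), or the seminorm $(\sum_\iota\sup_{t,t'}|a^\iota_t-a^\iota_{t'}|^2)^{1/2}$ on $\ell^2$-valued functions of $t$. It suffices to prove
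$$\|\mathcal N(M_tf)\|_p\lesssim\|f\|_p.\tag{2.1}$$
Indeed, $M_1$ is zero or an isometry, so (2.1) gives (a)–(c). Finite variation gives pointwise convergence, and dominated convergence gives norm convergence.

We write the proof for scalar $f$. For the third seminorm, read $|f|$ as the $\ell^2$ norm and $V^2(a)$ as $(\sum_\iota V^2(a^\iota)^2)^{1/2}$. Bounded linear operators between $L^p$ spaces extend to Hilbert-valued functions by the Marcinkiewicz–Zygmund inequality.

We use four standard facts.

* **(N1)** $\mathcal N\le V^2$.
* **(N2)** If $u_i\uparrow\infty$ and $b_t=a_t-a_{u_i}$ on $[u_i,u_{i+1})$, then $V^2(b)^2\lesssim\sum_iV^2(a_t:u_i\le t\le u_{i+1})^2$.
* **(N3)** The Rademacher–Menshov inequality [MSZ, Lemma 2.5]:
$$V^2(a_0,\dots,a_{2^h})\le\sqrt2\sum_{l=0}^h\Big(\sum_{0\le m<2^{h-l}}|a_{(m+1)2^l}-a_{m2^l}|^2\Big)^{1/2}.$$
* **(N4)** Inequality (2.1) holds when $M_t$ is replaced by a monotone family of conditional expectations. For $V^r$ this is Lépingle's inequality. The other cases follow from the $\ell^2$-valued Doob inequality and Burkholder's inequality.

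### 2.2. Reduction to a graded group

We use Calderón's transference principle. If a countable nilpotent group $\Gamma_0$ acts on $X$ on the right, then (2.1) on $X$ follows from the corresponding inequality for right translations on any discrete group containing $\Gamma_0$. To see this, bound the range of $t$, apply that inequality to $\gamma\mapsto f(x\gamma)$ cut off to Følner sets of $\Gamma_0$, and integrate in $x$.

**Lemma 3.** *It suffices to prove (2.1) on $\Gamma=\mathbb Z^d$, with $f(T(n)x)$ replaced by $f(xg(n))$, in the following setting.*

1. *$G=\mathbb R^d$ is a nilpotent Lie group in exponential coordinates, and its group law has integer coefficients. For certain positive integer weights $w_\alpha$, the maps $\delta_tx=(t^{w_\alpha}x_\alpha)_\alpha$ are automorphisms.*
2. *Each coordinate $g_\alpha$ of $g:\mathbb R^k\to G$ is an integer form of degree $w_\alpha$. The coordinates of weight one are $y_1,\dots,y_k$.*
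3. *The image of $g$ lies in no proper Lie subalgebra.*

*The pair $(G,g)$ depends only on $J$, $k$, the degrees and the step.*

*Proof.* Choose a positive integer $a$ such that all $aP_j$ have integer coefficients. In a free nilpotent group, the $a$-th powers of the generators freely generate a nilpotent subgroup, which acts on $X$ through the $T_j$. By transference we may therefore assume that the $P_j$ have integer coefficients. After conjugating the $T_j$ and replacing $f$ by $f\circ T(0)$, we may also assume $P_j(0)=0$.

Expand each $P_j$ into all nonconstant monomials up to the maximal degree, allowing zero coefficients. This gives $T(n)=S_b^{n^{\gamma_b}}\cdots S_1^{n^{\gamma_1}}$, where each $S_i$ is a power of some $T_j$. Take the free nilpotent Lie algebra of the given step on $X_1,\dots,X_b$, and give $X_i$ weight $|\gamma_i|$. The elements $\exp X_i$ freely generate a nilpotent group, which acts on the right by $x\cdot\exp X_i=S_ix$. Put
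$$g(y)=\exp(y^{\gamma_1}X_1)\cdots\exp(y^{\gamma_b}X_b)=\exp\Big(\sum_\gamma y^\gamma Y_\gamma\Big).$$
Then $x\cdot g(n)=T(n)x$.

Each $Y_\gamma$ is rational and homogeneous of weight $|\gamma|$. Those of weight one are linearly independent. Let $G$ correspond to the subalgebra generated by the $Y_\gamma$, and choose a rational homogeneous basis containing those of weight one.

Finally, multiply the $\alpha$-th coordinate by $a^{w_\alpha-1}$, where $a$ is now a sufficiently divisible integer. This multiplies each coefficient of ordinary degree $j$ in the group law by $a^{j-1}$. It therefore clears all denominators in the group law and in $g$. Apply transference to $\Gamma_0=\langle g(\mathbb Z^k)\rangle\subset\Gamma$. ∎

Put $D=\max w_\alpha$, $Q=\sum w_\alpha$ and $\rho(u)f(x)=f(xu)$. Haar measure on $G$ is Lebesgue measure. Every argument below also applies to $g^{-1}=-g$, and thus to adjoint operators.

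### 2.3. Cubes

On $G$, let $|x|=\max|x_\alpha|^{1/w_\alpha}$, and use the quasi-distance $|x^{-1}y|$. Let $\partial_tU$ be the set of points within distance $t$ of both $U$ and its complement.

By [C2, Theorem 11], repeating generations if necessary, there are nested partitions $\mathcal B_\ell$ ($\ell\in\mathbb Z$) of $G$, up to a null set, such that for $B\in\mathcal B_\ell$
$$\operatorname{diam}B\lesssim2^\ell,\qquad|B|\asymp2^{Q\ell},\qquad|\partial_{t2^\ell}B|\lesssim t^\eta|B|\quad(0<t\lesssim1).\tag{2.2}$$
Here $\eta>0$. After a generic left translation, the null set contains no rational point. All our estimates are uniform over such systems with given constants in (2.2). Let $E_\ell$ be the conditional expectation for $\mathcal B_\ell$.

Reduction modulo $q$ is a homomorphism on $\Gamma$. The group law is triangular, so for each residue class $\mathfrak c$ modulo $q$ the sets $\gamma[0,q)^d$, $\gamma\in\mathfrak c$, tile $G$. Hence, for bounded measurable $U$,
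$$\big|q^d\#(U\cap\mathfrak c)-|U|\big|\le|\partial_{Cq}U|.\tag{2.3}$$

### 2.4. Primes and bumps

Let $\lambda$ be the Haar probability measure on $\widehat{\mathbb Z}^{k'}\times(\widehat{\mathbb Z}^\times)^{k-k'}$. Let $I\subset\mathbb R^k$ be a cube contained in $[-CN,CN]^k$, of side at least $N\log^{-A}N$. For $q\le\log^AN$, the Siegel–Walfisz theorem gives
$$\sum_{n\in I,\ n\equiv b\ (q)}\varpi(n)=|I|\big(\lambda(b+q\widehat{\mathbb Z}^k)+O_A(\log^{-A}N)\big).\tag{2.4}$$
Covering by cubes, we obtain for convex $U\subset[-2N,2N]^k$
$$\sum_{\operatorname{dist}(n,\partial U)\le\epsilon N}\varpi(n)\lesssim_A\epsilon N^k\qquad(\log^{-A}N\le\epsilon\le1).\tag{2.5}$$
In particular, $\vartheta(t)=|t\Omega|(1+O_A(\log^{-A}t))$.

A *bump* is a function $K=\psi1_U$, where $U\subset[-2,2]^k$ is convex, $|\psi|\le1$, and $\psi$ is $1$-Lipschitz. Define operators on $\Gamma$ and on $G$, respectively, by
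$$M_{K,N}=N^{-k}\sum_n\varpi(n)K(n/N)\rho(g(n)),\qquad\mathcal M_{K,N}=N^{-k}\int K(y/N)\rho(g(y))\,dy.$$

## 3. Exponential sums over long words

For $\xi\in\mathbb T^d$ and $N\ge1$, set
$$\operatorname{ht}(\xi)=\min_{q\ge1}\max\big(q,\ \max_\alpha N^{w_\alpha}\|q\xi_\alpha\|_{\mathbb T}\big).$$
Summing over $q$ gives
$$|\{\operatorname{ht}\le H\}|\lesssim H^{d+1}N^{-Q}.\tag{3.1}$$
We need a form of the estimates of [Bi, BH] with no logarithmic loss.

**Lemma 4.** *Let $W=(W_1,\dots,W_d)$ be integer forms in $v$ variables, of degrees $w_\alpha$. Suppose that $\Sigma=\{z\in\mathbb C^v:\operatorname{rank}W'(z)<d\}$ has dimension at most $v-m$, where $1\le m\le v$. If $\Phi$ is smooth and supported in $[-3,3]^v$, then*
$$\Big|N^{-v}\sum_n\Phi(n/N)e(\xi\cdot W(n))\Big|\lesssim_W\|\Phi\|_{C^{2v}}\operatorname{ht}(\xi)^{-m/C_0},$$
*where $C_0$ depends only on $d$ and $D$.*

*Proof. Step 1: one degree.* Let $L\ge100$, and let $\psi$ be supported in $[-\frac15,\frac15]^v$ with $\|\psi\|_{C^{2v}}\lesssim1$. Let $w$ be one of the weights. Let $F$ be a real polynomial of degree at most $w$ whose part of degree $w$ is $\sum_{w_\alpha=w}\zeta_\alpha W_\alpha$. Suppose that
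$$\Big|L^{-v}\sum_y\psi(y/L)e(F(y))\Big|\gtrsim\delta,\qquad0<\delta\le1.$$
We claim that some integer $q\ge1$ satisfies
$$q,\ \ L^w\|q\zeta_\alpha\|_{\mathbb T}\ \lesssim\ \delta^{-C_1/m}\quad(w_\alpha=w),\qquad C_1=2^DdD.\tag{3.2}$$

For a linear phase $\beta\cdot y$, summation by parts bounds the normalized sum by $O((1+L\|\beta\|_{\mathbb T})^{-2v})$. If $w=1$, the linear forms $W_\alpha$ are independent, and Cramer's rule gives (3.2).

Let $w\ge2$. For $h=(h_1,\dots,h_{w-1})\in(\mathbb Z^v)^{w-1}$, form the integer matrix
$$\Theta(h)=(\partial_i\partial_{h_1}\cdots\partial_{h_{w-1}}W_\alpha)_{i\le v,\ w_\alpha=w},$$
and put $\beta(h)=\Theta(h)\zeta$. Weyl differencing $w-1$ times gives
$$\delta^{2^{w-1}}L^{v(w-1)}\lesssim\sum_{|h|_\infty\le2L/5}(1+L\|\beta(h)\|_{\mathbb T})^{-2v}.$$
Fix $h_2,\dots,h_{w-1}$ and divide $\mathbb T^v$ into cubes of side about $1/(2L)$. Subtracting values of $h_1$ for which $\beta(h)$ lies in the same cube, we bound the right side by a constant times
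$$\#\{h:|h|_\infty<L,\ \|\beta(h)\|_{\mathbb T}<1/L\}.$$

Davenport's shrinking lemma [Da, Lemma 12.6] states that, for a real symmetric $v\times v$ matrix $S$, $0<\epsilon\le1/L$ and $0<\theta\le1$,
$$\#\{u\in\mathbb Z^v:|u|_\infty<L,\ \|Su\|_{\mathbb T}<\epsilon\}\lesssim_v\theta^{-v}\#\{u\in\mathbb Z^v:|u|_\infty<\theta L,\ \|Su\|_{\mathbb T}<\theta\epsilon\}.$$
Apply it to each $h_j$ in turn. For $1\le Y\le L$ we get
$$\#\{h:|h|_\infty<Y,\ \|\beta(h)\|_{\mathbb T}<Y^{w-1}L^{-w}\}\gtrsim\delta^{2^{w-1}}Y^{v(w-1)}.\tag{3.3}$$

The complex points $h$ at which $\Theta(h)$ has dependent columns form an algebraic cone. Its intersection with the diagonal $h_1=\dots=h_{w-1}$ lies in a copy of $\Sigma$. By the affine dimension theorem, the cone has codimension at least $m$. It therefore contains $O(Y^{v(w-1)-m})$ of the points in (3.3).

Take $Y=C\delta^{-2^{w-1}/m}$ with $C$ large. If $Y>L$, then (3.2) holds with $q=1$. Otherwise $\Theta(h)$ has independent columns for some $h$ counted in (3.3). Let $q$ be the absolute value of a nonzero maximal minor. Cramer's rule bounds $q$ and $L^w\|q\zeta_\alpha\|_{\mathbb T}$ by $O(Y^{(w-1)d})$. This proves (3.2).

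*Step 2: descending through the degrees.* Normalize $\|\Phi\|_{C^{2v}}=1$, and suppose that the sum in the lemma has modulus at least $\delta$. Suppose we have $q\le H$ with $\|q\xi_\alpha\|_{\mathbb T}\le HN^{-w_\alpha}$ whenever $w_\alpha>w$. Initially $w=D$ and $q=H=1$. For these $\alpha$, write $\xi_\alpha=a_\alpha/q+\theta_\alpha$ with $|\theta_\alpha|\le HN^{-w_\alpha}$.

Put $L=N/(qH)$, and assume first that $L\ge100$. Split the sum into residue classes modulo $q$, and use a smooth partition of unity at scale $N/(100H)$. There are $O((qH)^v)$ pieces. Parametrize each by $n=n_0+qy$. One piece has modulus $\gtrsim\delta$ when normalized by $L^{-v}$.

On that piece the factors $e(a_\alpha W_\alpha(n)/q)$ are constant. The factors $e(\theta_\alpha W_\alpha(n))$ have bounded derivatives in $y/L$, so they can be absorbed into $\psi$. Step 1 applies with $\zeta_\alpha=q^w\xi_\alpha$. It gives $q'\lesssim\delta^{-C_1/m}$ with
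$$\|q'q^w\xi_\alpha\|_{\mathbb T}\lesssim\delta^{-C_1/m}H^{2w}N^{-w}\qquad(w_\alpha=w).$$
If $L<100$, this holds trivially with $q'=1$.

Replace $q$ by $q'q^w$ and $H$ by $C\delta^{-C_1/m}H^{2w}$, and pass to the next lower weight. After at most $D$ steps, $\operatorname{ht}(\xi)\lesssim\delta^{-C_0/m}$. ∎

The group structure supplies the rank hypothesis.

**Lemma 5.** *There is $r_0$ such that the word*
$$W(y_1,\dots,y_{2r_0})=g(y_1)^{-1}g(y_2)\cdots g(y_{2r_0-1})^{-1}g(y_{2r_0})$$
*satisfies the hypothesis of Lemma 4 with $m/C_0\ge d+2$.*

*Proof.* The coordinates of such a word are integer forms of degrees $w_\alpha$. As $r_0$ grows, the Zariski closures of the complex images form an increasing chain of irreducible varieties. The chain stabilizes at a connected algebraic subgroup containing the image of $g$. By Lemma 3(3), this is the whole group. So some word $W_0$ of this form is dominant, and its singular locus $\Sigma_0$ is a proper subvariety.

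Take $W=W_0(z_1)\cdots W_0(z_m)$. Left and right translations have invertible differentials. Thus $W'$ has full rank as soon as one $z_j\notin\Sigma_0$. Hence $\Sigma\subset\Sigma_0^m$, which has codimension at least $m$. Since $C_0$ does not depend on $m$, we may take $m$ as large as required. ∎

## 4. The Weyl inequality

The next two lemmas are needed only for prime variables. We write $U^s[N]$ for the normalized Gowers norm on $\{1,\dots,N\}$.

**Lemma 6.** *If $h:\mathbb Z\to\Gamma$ is polynomial with $\deg h_\alpha\le w_\alpha$, then*
$$\Big\|N^{-1}\sum_{n=1}^Na(n)\rho(h(n))\Big\|\lesssim\|a\|_{U^{D+1}[N]}.$$

*Proof.* Extend $a$ by zero. Since $\|S\|^2=\|S^*S\|$, the square of the left side is at most
$$N^{-1}\sum_{|u|<N}\Big\|N^{-1}\sum_n\overline{a(n)}a(n+u)\rho\big(h(n)^{-1}h(n+u)\big)\Big\|.$$
We can write $(x^{-1}y)_\alpha=\sum_\beta(y_\beta-x_\beta)F_{\alpha\beta}(x,y)$, with $F_{\alpha\beta}$ of weighted degree $w_\alpha-w_\beta$. So if $\deg h_\alpha\le w_\alpha-j$ for all $\alpha$, with $j\ge0$, the differenced sequence has degrees at most $w_\alpha-j-1$. After $D$ iterations the sequence is constant in $n$. Cauchy–Schwarz in the shifts finishes the proof. ∎

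We use one deep fact about primes. Let $\Lambda$ be the von Mangoldt function, let $z=\exp(\log^{1/10}N)$, and put $\Lambda_z(n)=\prod_{\wp<z}\frac{\wp}{\wp-1}1_{\wp\nmid n}$. Then
$$\|\Lambda-\Lambda_z\|_{U^s[N]}\lesssim_{s,A}\log^{-A}N\qquad\text{for all }s,A.\tag{4.1}$$
This is due to Leng [Le, §5], using the inverse theorem of [LSS] and the treatment of Siegel zeros in [TT]. The constants are ineffective.

We deduce an approximation with small denominators. Compare [KMTT], which treats correlations with polynomial phases.

**Lemma 7.** *Let $1\le Y\le\log^AN$, with $N$ large in terms of $A$. There is an even function $\Lambda^\sharp(n)=\sum_\theta c_\theta e(\theta n)$, where the $\theta$ are rationals with denominators at most $Y$ and $\sum|c_\theta|\le Y$, such that $\Lambda'=\Lambda^\sharp+\Lambda^\flat+\Lambda^{\rm err}$ on $\{1,\dots,N\}$ and*
$$\mathbb E_{n\le N}|\Lambda^\sharp|\lesssim\log^2(2Y),\qquad\|\Lambda^\flat\|_{U^{D+1}[N]}+\mathbb E_{n\le N}|\Lambda^{\rm err}|\lesssim_AY^{-c}.$$
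*Here $c$ depends only on $D$.*

*Proof.* Put $b_\wp(n)=(1-\wp1_{\wp\mid n})/(\wp-1)$. This function has mean zero and modulus at most $1$, and $|b_\wp|$ has mean $2/\wp$. With $b_q=\prod_{\wp\mid q}b_\wp$, we have $\Lambda_z=\sum_qb_q$, summed over squarefree $q$ with prime factors below $z$.

Take $\Lambda^\sharp=\sum_{q\le Y}b_q$. Each $b_q$ has Fourier coefficients of total modulus $1$, and $|b_q|$ has mean $2^{\omega(q)}/q$, where $\omega$ counts prime factors. This gives the claims about $\Lambda^\sharp$.

Let $V=2^{D+1}$ and $\epsilon=1/(4V)$. By Rankin's trick,
$$\sum_{q>N^\epsilon}|b_q(n)|\le N^{-\epsilon/\log z}\prod_{\wp<z}(1+3|b_\wp(n)|)\lesssim e^{-\epsilon\log^{9/10}N}(\log N)^34^{\omega(n)}.$$
The mean of this bound is smaller than any negative power of $\log N$, as is the mean of $\Lambda-\Lambda'$. These terms form $\Lambda^{\rm err}$.

By (4.1), it remains to bound the Gowers norm of $\sum_{Y<q\le N^\epsilon}b_q$. Expand its $V$-th power as a sum over tuples $(q_\sigma)$, $\sigma\in\{0,1\}^{D+1}$. Replace each average by the average over complete residue classes. Lattice point counting in a convex body bounds the total error by $O(N^{2V\epsilon-1})=O(N^{-1/2})$.

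Each complete average factors over the primes dividing $q=\operatorname{lcm}(q_\sigma)>Y$. Any three of the forms $n+\sigma\cdot h$ are linearly independent modulo every prime. So the factor at $\wp$ vanishes if $\wp$ divides just one or two of the $q_\sigma$, and otherwise has modulus at most $(2/\wp)^3$. The total is at most $\sum_{q>Y}C^{\omega(q)}q^{-3}\lesssim Y^{-1}$. ∎

Call $(N,R,\ell)$ *$A$-admissible* if $N$ is sufficiently large in terms of $A$ and
$$1\le R\le\log^AN,\qquad N\log^{-A}N\le2^\ell\le N.$$
Let $P$ be the orthogonal projection of $\ell^2(\Gamma)$ onto the functions that agree, on each cube of $\mathcal B_\ell$, with a sum of periodic functions of periods $q\le R$.

**Proposition 8 (Weyl inequality).** *Let $K$ be a bump and $M=M_{K,N}$. If $(N,R,\ell)$ is $A$-admissible and $2^\ell\le N/R^2$, then*
$$\|M(I-P)\|+\|(I-P)M\|\lesssim_AR^{-c},$$
*where $c>0$ does not depend on $A$.*

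*Proof.* Passing to $g^{-1}$, it suffices to treat the first term. Let $\epsilon^{-1}$ and $Y$ be small positive powers of $R$, chosen below.

Mollify $K$ at scale $\epsilon$. This gives $\phi$ supported in $[-3,3]^k$ with $\|\phi\|_{C^j}\lesssim_j\epsilon^{-j}$. By (2.4) and (2.5), replacing $K$ by $\phi$ changes $M$ by $O_A(\epsilon)$.

Next replace $\Lambda'$ by $\Lambda^\sharp$, one variable at a time. To bound the error, expand $\phi$ on $[-3,3]^k$ in a Fourier series with coefficient sum $O(\epsilon^{-C})$. Fix the other variables, and apply Lemmas 6 and 7 to the positive and negative ranges. The value $0$ is negligible, and linear phases do not change the Gowers norm. The error is $O_A(\epsilon^{-C}Y^{-c})$.

We are left with a combination, with coefficient sum at most $Y^k$, of operators
$$S=N^{-k}\sum_n\phi(n/N)e(\theta\cdot n)\rho(g(n)),$$
where $\theta$ has denominator at most $Y^k\le R^{1/2}$. Regard $\theta$ as a frequency in the coordinates of weight one. These coordinates add under multiplication, so
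$$(S^*S)^{r_0}=\sum_{x\in\Gamma}e(\theta\cdot x)\nu(x)\rho(x).$$
Here $\nu$ is supported in $|x|\lesssim N$, and $\widehat\nu(\xi)=\sum_x\nu(x)e(\xi\cdot x)$ is an exponential sum over the word of Lemma 5. Lemma 4 and (3.1) give
$$N^Q\int_{\operatorname{ht}\ge H}|\widehat\nu|\lesssim\epsilon^{-C}H^{-1}\qquad(H\ge1).\tag{4.2}$$

Fix a smooth compactly supported $\chi$ equal to $1$ on $\delta_{1/N}\operatorname{supp}\nu$. By Fourier inversion, $(S^*S)^{r_0}=N^Q\int\widehat\nu(\xi)U_\xi\,d\xi$, where $U_\xi$ has kernel
$$N^{-Q}\chi(\delta_{1/N}(x^{-1}y))\,e\big((\theta-\xi)\cdot(x^{-1}y)\big).$$
Schur's test gives $\|U_\xi\|\lesssim1$.

Suppose $\operatorname{ht}(\xi)\le R^{1/2}$. Then the kernel is a unimodular function of period $q\le R$ times $N^{-Q}\psi(\delta_{1/N}(x^{-1}y))$, where $\psi$ has bounded support and Lipschitz constant $O(R)$. Inside $\psi$, replace $y$ by a fixed point of its cube. The resulting operator annihilates $\ker P$. By Schur's test it differs from $U_\xi$ by $O(R2^\ell/N)=O(1/R)$.

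Together with (4.2), this shows that every unit vector $f\in\ker P$ satisfies
$$\|Sf\|_2^{2r_0}\le\langle(S^*S)^{r_0}f,f\rangle\lesssim\epsilon^{-C}R^{-1/2}.$$
Consequently
$$\|M(I-P)\|\lesssim_A\epsilon+\epsilon^{-C}Y^{-c}+\epsilon^{-C}Y^kR^{-1/(4r_0)}.$$
Take $Y=R^{1/(8kr_0)}$, and let $\epsilon^{-1}$ be a sufficiently small power of $Y$. ∎

## 5. The adelic model

The group law makes $Z=\widehat{\mathbb Z}^d$ a compact group containing $\Gamma$. Translations permute the residue classes modulo each $q$, so its Haar probability measure is the additive one. Define
$$\mathfrak GF(z)=\int F(zg(u))\,d\lambda(u).$$
For a finite set $\mathcal Q\subset\mathbb N$, let $\Pi_{\mathcal Q}$ be the orthogonal projection onto the sum of the spaces of $q$-periodic functions on $Z$, $q\in\mathcal Q$. Its range is translation invariant, so it commutes with $\mathfrak G$. Its range is also spanned by finitely many additive characters, so it extends to finite measures. We let operators on $G$ and on $Z$ act on $G\times Z$.

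For $B\in\mathcal B_\ell$, let $\nu_B$ be the measure on $Z$ giving mass $|B|^{-1}$ to each point of $B\cap\Gamma$. For $f$ on $\Gamma$, set
$$\mathcal E_{\ell,\mathcal Q}f(x,\cdot)=\Pi_{\mathcal Q}(f\nu_B)\qquad(x\in B\in\mathcal B_\ell).$$
Directly from the definition,
$$\mathcal E_{\ell,\mathcal Q}^*F(\gamma)=(E_\ell\Pi_{\mathcal Q}F)(\gamma,\gamma),\qquad\mathcal E_{\ell,\mathcal Q}=E_\ell\Pi_{\mathcal Q}\,\mathcal E_{\ell',\mathcal Q'}\quad(\ell'\le\ell,\ \mathcal Q\subset\mathcal Q').\tag{5.1}$$
When $\mathcal Q=\{q\le R\}$, we abbreviate $\Pi_R=\Pi_{\mathcal Q}$, $\mathcal E=\mathcal E_{\ell,\mathcal Q}$ and $\mathbb P=E_\ell\Pi_R$. In this section $M=M_{K,N}$ and $\mathcal M=\mathcal M_{K,N}$ for a bump $K$.

**Lemma 9.** *If $(N,R,\ell)$ is $A$-admissible, then*
$$\|\mathcal E\mathcal E^*-\mathbb P\|+\|\mathcal EM\mathcal E^*-\mathbb P\mathcal M\mathfrak G\mathbb P\|\lesssim_A\log^{-A}N.$$

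*Proof.* The range of $\mathbb P$ has the orthonormal basis $|B|^{-1/2}1_B(x)e(\xi\cdot z)$, where $B\in\mathcal B_\ell$ and $\xi$ has denominator at most $R$. In this basis, each row and column of our operators has $\log^{O_A(1)}N$ nonzero entries. By Schur's test, it suffices to compare entries with error $O(\log^{-A'}N)$ for every $A'$.

An entry of $\mathcal EM\mathcal E^*$ is
$$\frac{N^{-k}}{(|B||B'|)^{1/2}}\sum_n\varpi(n)K(n/N)\sum_{\gamma\in\Gamma\cap B'\cap Bg(n)^{-1}}e\big(\xi\cdot(\gamma g(n))-\xi'\cdot\gamma\big).$$
The phase has a period $q\le R^2$ in both $\gamma$ and $n$. By scaling, $|h^{-1}uh|\lesssim N(|u|/N)^{1/D}$ when $|h|,|u|\lesssim N$. So (2.2) and (2.3) show that the inner sum equals
$$|B'\cap Bg(n)^{-1}|\,\sigma(n)+O_A(N^{-c}|B|),\qquad\sigma(n)=\int_Ze\big(\xi\cdot(zg(n))-\xi'\cdot z\big)\,dz.$$

For $y,y'=O(N)$ we have $|g(y)^{-1}g(y')|\lesssim N(|y-y'|/N)^{1/D}$. By (2.2), the ratio $|B'\cap Bg(y)^{-1}|/|B|$ is therefore Hölder continuous in $y/N$, with exponent $\eta/D$ and constant $\log^{O_A(1)}N$.

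Divide the range of $n$ into cubes of side $N\log^{-A''}N$, with $A''$ large. Use (2.5) for the cubes meeting the boundary of the convex set defining $K$, and (2.4) for the others. Up to the permitted error, the entry is
$$\frac{N^{-k}}{(|B||B'|)^{1/2}}\int K(y/N)\,|B'\cap Bg(y)^{-1}|\,dy\ \int\sigma\,d\lambda.$$
This is the corresponding entry of $\mathcal M\mathfrak G$. The entries of $\mathcal E\mathcal E^*$ are handled by (2.2) and (2.3) alone. ∎

**Proposition 10.** *Let $R\ge1$ and $2^\ell\le N/R^2$. If $(N,R,\ell)$ is $A$-admissible, then*
$$\|M-\mathcal E^*\mathcal M\mathfrak G\mathcal E\|\lesssim_AR^{-c},\tag{5.2}$$
*with $c$ independent of $A$. Without any admissibility assumption,*
$$\|\mathcal M\mathfrak G-\mathbb P\mathcal M\mathfrak G\mathbb P\|\lesssim R^{-c}.\tag{5.3}$$
*In particular, for all $2^\ell\le N$ and all $R\ge1$,*
$$\|\mathcal M-E_\ell\mathcal ME_\ell\|\lesssim(2^\ell/N)^c,\qquad\|\mathfrak G(I-\Pi_R)\|\lesssim R^{-c}.\tag{5.4}$$

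*Proof.* By Lemma 9, $\mathcal E^*$ maps the range of $\mathbb P$ almost isometrically onto the range of $P$. Thus $\|\mathcal E^*\mathcal E-P\|\lesssim_A1/R$. Proposition 8 gives $M=\mathcal E^*(\mathcal EM\mathcal E^*)\mathcal E+O_A(R^{-c})$, and Lemma 9 then gives (5.2).

For (5.3), take $\ell'\le\ell$ and $R'\ge R$, with associated operators $\mathbb P'$ and $\mathcal E'$. Consider
$$\|\mathbb P'\mathcal M\mathfrak G\mathbb P'-\mathbb P\mathcal M\mathfrak G\mathbb P\|.$$
This norm is unchanged if we dilate the cubes by $\delta_{2^h}$ and replace $(N,\ell,\ell')$ by $(2^hN,\ell+h,\ell'+h)$. For a large integer $h$, both triples are $1$-admissible.

Multiply (5.2) by $\mathcal E'$ on the left and $\mathcal E'^*$ on the right. Using $\mathcal E=\mathbb P\mathcal E'$ and Lemma 9, we find that the displayed norm is $O(R^{-c})$, uniformly in $\ell'$ and $R'$. As $\ell'\to-\infty$ and $R'\to\infty$, we have $\mathbb P'\to I$ strongly. This proves (5.3).

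The first bound in (5.4) follows by testing on functions independent of $z$. For the second, fix a nonzero $\mathcal M$ and multiply (5.3) on the right by $I-\Pi_R$. ∎

## 6. A sampling theorem on $L^p$

Fix an integer $\kappa\ge2$. For an integer $R\ge1$, put $q_R=\operatorname{lcm}(1,\dots,R)$, so that $q_R\le4^R$. Call a prime *large* if $R^{1/\kappa}<\wp\le R$. Let $\mathcal Q(R)$ be the set of divisors of $q_R$ with at most $\kappa$ distinct large prime factors. These sets increase with $R$, and $\mathcal Q(R)\supset\{1,\dots,R\}$.

**Proposition 11.** *For $1<p<\infty$ and $\ell\ge R^{2/\kappa}$,*
$$\|\Pi_{\mathcal Q(R)}\|_{L^p(Z)\to L^p(Z)}+\|\mathcal E_{\ell,\mathcal Q(R)}\|_{\ell^p(\Gamma)\to L^p(G\times Z)}\lesssim_{p,\kappa}1.$$

*Proof.* Write $\Pi=\Pi_{\mathcal Q(R)}$. We may work on $(\mathbb Z/q_R\mathbb Z)^d$, which is a product probability space with one coordinate for each prime up to $R$. Let $\mathbb E_\wp$ integrate out the coordinate $\wp$. For a set $S$ of large primes, put
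$$H_S=\prod_{\wp\in S}(I-\mathbb E_\wp)\prod_{\wp\notin S,\ \wp\text{ large}}\mathbb E_\wp\,H.$$
Then $H=\sum_SH_S$ and $\Pi H=\sum_{|S|\le\kappa}H_S$. Say that $H$ has *degree* at most $j$ if $H_S=0$ whenever $|S|>j$. Degree is subadditive under products.

Fix an even integer $m\ge\max(p,p')$, and let $\nu=\nu_B$ with $B\in\mathcal B_\ell$. We first show that
$$\int H\,d\nu\lesssim\int H\,dz\qquad\text{whenever $H\ge0$ has degree at most $m\kappa$.}\tag{6.1}$$
There are $O(R^{m\kappa})$ relevant sets $S$. Each $H_S$ satisfies $\|H_S\|_1\le2^{m\kappa}\|H\|_1$ and has a period $q\le R^{R^{1/\kappa}+m\kappa}$. For large $R$, (2.2) and (2.3) give
$$\Big|\int H\,d\nu-\int H\,dz\Big|\lesssim R^{m\kappa}\big(R^{R^{1/\kappa}+m\kappa}2^{-\ell}\big)^\eta\|H\|_1\lesssim\|H\|_1.$$
For bounded $R$, (6.1) holds because $\nu$ has bounded mass.

For $0\le u\le1$, consider the noise operator
$$\mathsf T_u=\prod_{\wp\text{ large}}\big(uI+(1-u)\mathbb E_\wp\big).$$
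It is positive, preserves constants and integrals, and multiplies $H_S$ by $u^{|S|}$. Fix distinct $u_0,\dots,u_{m\kappa}\in(0,1)$. Inverting a Vandermonde matrix gives constants $c_j$, depending only on $m$ and $\kappa$, such that
$$\Pi=\sum_jc_j\mathsf T_{u_j}\quad\text{on functions of degree at most }m\kappa.$$

Let $F=\Pi(f\nu)$ and $F^\dagger=|F|^{m-2}F$. Both $F^\dagger$ and $|F|^m$ have degree at most $m\kappa$. By Jensen's inequality and (6.1),
$$\int|\Pi F^\dagger|^{m'}d\nu\lesssim\sum_j\int\mathsf T_{u_j}(|F|^m)\,d\nu\lesssim\|F\|_m^m.$$
Therefore
$$\|F\|_m^m=\int f\,\overline{\Pi F^\dagger}\,d\nu\lesssim\|f\|_{L^m(\nu)}\|F\|_m^{m-1}.$$
So $f\mapsto\Pi(f\nu)$ is bounded from $L^m(\nu)$ to $L^m(Z)$.

The same argument with Haar measure in place of $\nu$ shows that $\Pi$ is bounded on $L^m(Z)$. By duality and interpolation, it is bounded on $L^p(Z)$.

By (6.1) we also have $\|\Pi H\|_{L^m(\nu)}\lesssim\|\Pi H\|_m\lesssim\|H\|_m$. By duality, $f\mapsto\Pi(f\nu)$ is bounded from $L^{m'}(\nu)$ to $L^{m'}(Z)$. Interpolation gives
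$$|B|\,\|\Pi(f\nu_B)\|_p^p\lesssim\sum_{\gamma\in B\cap\Gamma}|f(\gamma)|^p.$$
Sum over $B$. ∎

## 7. The real group

Let $K_t=|t\Omega|^{-1}1_{t\Omega}$ for averages, and $K_t=\mathcal K1_{t\Omega\setminus\Omega}$ for singular integrals. Put $\mathcal M_t=\int K_t(y)\rho(g(y))\,dy$. For $1\le N\le t\le t'\le2N$:

* The function $N^k(K_{t'}-K_t)(N\,\cdot)$ has integral zero and is a combination of two bumps with bounded coefficients. In the singular case, cut $\mathcal K$ off near the origin.
* $\|K_{t'}-K_t\|_1\lesssim(t'-t)/N$.
* The total variation of $t\mapsto K_t(y)$ on $[N,2N]$ is $O(N^{-k}1_{|y|\le2N})$.

**Proposition 12.** *For $1<p<\infty$, we have $\|\mathcal N(\mathcal M_tF)\|_{L^p(G)}\lesssim\|F\|_{L^p(G)}$.*

*Proof.* We use martingale comparison and bootstrapping, in the spirit of [C1, JSW, MSZ]. By density, assume $F\in L^2\cap L^p$. Let $\Delta_\ell=E_{\ell-1}-E_\ell$, so that $\sum_\ell\Delta_\ell=I$. If $S=\mathcal M_{t'}-\mathcal M_t$ with $t,t'\in[2^j,2^{j+1}]$, then
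$$\|S\Delta_{j+b}\|+\|\Delta_{j+b}S\|\lesssim2^{-c|b|}.\tag{7.1}$$
For $b\le0$ this follows from (5.4). For $b>0$, use the vanishing integral and the bound $\|(\rho(u)-I)E_\ell\|\lesssim(|u|2^{-\ell})^{\eta/2}$, which follows from (2.2).

Let $\mathcal A_j$ be the average of $\rho(g(y))$ over $|y|<2^{j+1}$. Suppose that, for some $1<q<\infty$,
$$\Big\|\Big(\sum_{j\ge0}(\mathcal A_j|F_j|)^2\Big)^{1/2}\Big\|_q\lesssim\Big\|\Big(\sum_{j\ge0}|F_j|^2\Big)^{1/2}\Big\|_q.\tag{7.2}$$
This is trivial for $q=2$. We deduce the proposition for $p=2$ and for $p$ strictly between $q$ and $2$. By (N1) and (N2), we may treat dyadic times and short variations separately.

*Dyadic times.* Let $S_j=\mathcal M_{2^{j+1}}-\mathcal M_{2^j}$ and $U_{a,b}=\sum_{j\ge0}\Delta_{j+a}S_j\Delta_{j+b}$. Then
$$\mathcal M_{2^n}-\mathcal M_1=\sum_{a,b\in\mathbb Z}(I-E_{n-1+a})U_{a,b}.$$
Orthogonality and (7.1) give $\|U_{a,b}\|\lesssim2^{-c(|a|+|b|)}$. Burkholder's inequality, the $\ell^2$-valued Doob inequality and (7.2) give $\|U_{a,b}\|_{q\to q}\lesssim1$. Interpolate, apply (N4), and sum over $a$ and $b$.

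*Short variations.* Let $S_{j,h,m}$, $0\le m<2^h$, be the increments of $\mathcal M_t$ over $2^h$ equal subintervals of $[2^j,2^{j+1}]$. By (N3) and continuity in $t$, it suffices to sum, over $h\ge0$ and $b\in\mathbb Z$, the $L^p$ norms of
$$\Big(\sum_{j,m}|S_{j,h,m}\Delta_{j+b}F|^2\Big)^{1/2}.$$
The $L^2$ operator bound is $O(2^{h/2}\min(2^{-h},2^{-c|b|}))=O(2^{-h/4-c|b|/4})$. The $L^q$ bound is $O(1)$, by Burkholder's inequality, (7.2), and $\sum_m|S_{j,h,m}F|\lesssim\mathcal A_j|F|$. Interpolation gives a summable bound.

It remains to prove (7.2) for all $q$. Suppose the proposition holds at some $p\le2$. Applied to ball averages, it shows that $(F_j)\mapsto(\mathcal A_jF_j)$ is bounded on $L^p(\ell^\infty)$. This map is also bounded on $L^1(\ell^1)$. Interpolation gives (7.2) for $2/q=1+1/p$. Starting at $p=2$ and iterating, we reach every $q\in(1,2]$. Duality, applied to $g^{-1}$, gives $q>2$. ∎

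## 8. Proof of Theorem 1

We prove (2.1) on $\Gamma$. Put $p_0=\min(p,2)$, fix $0<\tau<1-1/p_0$, and set $N_i=2^{i^\tau}$. We will choose $\kappa$ large, and then a large constant $i_0$. The range $t\le N_{i_0}$ is harmless, since there $M_t$ is bounded and changes only $O(1)$ times.

### Short intervals

We have $N_{i+1}/N_i-1\asymp i^{\tau-1}$, which is comparable to a fixed negative power of $\log N_i$. By (2.5) and the asymptotic for $\vartheta$, the total variations on $[N_i,N_{i+1}]$ of the coefficients of $M_t$ sum to $O(i^{\tau-1})$. Therefore
$$\Big\|\Big(\sum_{i\ge i_0}V^2(M_tf:N_i\le t\le N_{i+1})^2\Big)^{1/2}\Big\|_p\lesssim\Big(\sum_ii^{(\tau-1)p_0}\Big)^{1/p_0}\|f\|_p\lesssim\|f\|_p.$$
For a sequence $(a_i)$, let $\mathcal N[a_i]$ denote $\mathcal N$ applied to $t\mapsto\sum_{i:\,N_{i+1}\le t}a_i$. By (N1) and (N2), it remains to bound $\mathcal N[(M_{N_{i+1}}-M_{N_i})f:i\ge i_0]$.

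### Decomposing the increments

Put $\mathcal D_i=\mathcal M_{N_{i+1}}-\mathcal M_{N_i}$. For $s\ge0$, write
$$\Pi^s=\Pi_{\mathcal Q(2^s)},\qquad\mathcal J_{\ell,s}=\mathcal E_{\ell,\mathcal Q(2^s)},\qquad\mathfrak G_s=\mathfrak G(\Pi^s-\Pi^{s-1}),$$
where $\Pi^{-1}=0$. By (5.4), Proposition 11 and interpolation,
$$\|\mathfrak G_s\|_{p\to p}\lesssim2^{-c_ps}.\tag{8.1}$$

Define
$$\ell_s=\lceil2^{2s/\kappa}\rceil,\qquad L_s=2^{s+1},\qquad\ell(i)=\lfloor i^\tau/2\rfloor.$$
Let $s(i)$ be the largest $s$ with $\ell_s\le\ell(i)$. Then $2^{s(i)}\asymp_\kappa i^{\tau\kappa/2}$. For $s\le s(i)$, put $\ell(i,s)=\ell_s$ if $\ell(i)<L_s$, and $\ell(i,s)=L_s$ otherwise. We claim that, for $\kappa$ large,
$$\Big\|M_{N_{i+1}}-M_{N_i}-\sum_{s\le s(i)}\mathcal J_{\ell(i,s),s}^*\,\mathcal D_i\mathfrak G_s\,\mathcal J_{\ell(i,s),s}\Big\|_{p\to p}\lesssim i^{-2}.\tag{8.2}$$

Replacing $\vartheta(t)$ by $|t\Omega|$ costs $O(i^{-2})$. After this replacement, the increment is a bounded combination $M$ of two operators $M_{K,N_i}$, and its real counterpart is $\mathcal D_i$.

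Take $R=2^{s(i)}$, and let $\ell$ be maximal with $2^\ell\le N_i/R^2$. For $i\ge i_0$, the triple $(N_i,R,\ell)$ is $2\kappa$-admissible and $\ell\ge\ell(i)$. Put $\mathcal J=\mathcal J_{\ell(i),s(i)}$. By (5.1), $\mathcal E=\mathbb P\mathcal J$. So (5.2), (5.3) and Proposition 11 give
$$\|M-\mathcal J^*\mathcal D_i\mathfrak G\mathcal J\|\lesssim_\kappa R^{-c}.$$
By Proposition 11, the same difference is $O_{q,\kappa}(1)$ on every $\ell^q$, $1<q<\infty$. It is therefore $O_\kappa(R^{-c_p})$ on $\ell^p$, with $c_p$ independent of $\kappa$. Fix $\kappa$ with $c_p\tau\kappa\ge4$. The difference is then $O(i^{-2})$.

By (5.1),
$$\mathcal J^*\mathcal D_i\mathfrak G\mathcal J=\sum_{s\le s(i)}\mathcal J_{\ell(i,s),s}^*\,(E_{\ell(i)}\mathcal D_iE_{\ell(i)})\,\mathfrak G_s\,\mathcal J_{\ell(i,s),s}.$$
By (5.4) and interpolation, $\|\mathcal D_i-E_{\ell(i)}\mathcal D_iE_{\ell(i)}\|_{p\to p}\lesssim N_i^{-c}$. Together with (8.1), this proves (8.2).

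The errors in (8.2) are summable, so (N1) disposes of them. Now fix $s$ and consider the two ranges of $i\ge i_0$.

### Small scales: $\ell_s\le\ell(i)<L_s$

These $i$ form an interval of length at most $2^{C(s+1)}$. Put $\mathcal J=\mathcal J_{\ell_s,s}$ and $F=\mathfrak G_s\mathcal Jf$. Then $\|F\|_p\lesssim2^{-c_ps}\|f\|_p$.

By (N1) and (N3), $\mathcal N[\mathcal J^*\mathcal D_iF]$ over this interval is bounded by a sum of $O(s+1)$ expressions
$$\Big(\sum_m|\mathcal J^*(\mathcal M_{u_{m+1}}-\mathcal M_{u_m})F|^2\Big)^{1/2},$$
each with a fixed increasing sequence $(u_m)$. Proposition 11 and the Marcinkiewicz–Zygmund inequality remove $\mathcal J^*$. The oscillation case of Proposition 12, applied for each $z\in Z$, bounds what remains by $O(\|F\|_p)$. This range contributes $O((s+1)2^{-c_ps}\|f\|_p)$.

### Large scales: $\ell(i)\ge L_s$

Let $q=q_{2^s}\le2^{L_s}$ and $\mathcal I=\mathcal E_{L_s,\{q':\,q'\mid q\}}$. Explicitly,
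$$\mathcal If(x,z)=\frac{q^d}{|B|}\sum_{\gamma\in B\cap\Gamma,\ \gamma\equiv z\ (q)}f(\gamma)\qquad(x\in B\in\mathcal B_{L_s}).$$
This operator is positive and bounded from $\ell^1$ to $L^1$. By (2.2) and (2.3), it is bounded from $\ell^\infty$ to $L^\infty$. So $\mathcal I$ and $\mathcal I^*$ are bounded for every exponent, uniformly in $s$.

Since $\mathcal J_{L_s,s}=\Pi^s\mathcal I$ and $\Pi^s\mathfrak G_s\Pi^s=\mathfrak G_s$, the term in (8.2) equals $\mathcal I^*\mathcal D_i\mathfrak G_s\mathcal I$. By positivity and Minkowski's inequality,
$$\mathcal N[\mathcal I^*\mathcal D_i\mathfrak G_s\mathcal If]\le\mathcal I^*\big(\mathcal N[\mathcal D_i\mathfrak G_s\mathcal If]\big).$$
The partial sums of the $\mathcal D_i$ telescope to $\mathcal M_{u(t)}$ minus a fixed operator, with $u$ nondecreasing. Proposition 12 is stable under such a change of time, because its oscillation bound is uniform in the sequence. By (8.1), this range contributes $O(2^{-c_ps}\|f\|_p)$.

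Summing over $s$ proves (2.1), and with it Theorem 1. ∎
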